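# Mather–Thurston Theorems between $C^1$ and $C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every manifold bundle is cobordant to one with a flat connection of class $C^1$, while in class $C^2$ Bott's vanishing theorem forbids this. We locate the transition. For foliations of codimension $n$ and class $C^{1+\alpha}$, the real Pontryagin ring of the normal bundle vanishes above degree $n/\alpha+n(n+3)/2$, and it acquires no relation up to degree $n/\alpha-n$. Hence for $n\ge2$ Haefliger's classifying space, which is contractible in class $C^1$, is contractible in no class $C^r$ with $r>1$. Its rational connectivity is $n/(r-1)$ up to an additive constant depending only on $n$. For fibers of dimension $n$ and bases of dimension $p$, a multiple of every bundle can be flattened up to cobordism in class $1+n/p-O(p^{-2})$. For even $n$, sphere bundles show that this is sharp.

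## 1. Introduction

Two classical results about flat bundles point in opposite directions. Let $X$ be a closed $n$-manifold and $X\to B\to V$ a bundle. Call it *$C^r$-flat* if its structure group reduces to the discrete group $\mathrm{Diff}^r(X)^\delta$. Then $B$ carries a $C^r$ foliation of codimension $n$ whose normal bundle is the vertical tangent bundle.

Bott [Bot70] proved that for $r\geq2$ the real Pontryagin ring of such a normal bundle vanishes above degree $2n$. So many bundles are not even cobordant to $C^2$-flat ones. On the other hand, by work of Mather, Thurston and Tsuboi, every bundle is cobordant to a $C^1$-flat one.

Both are statements about one space. Let $B\Gamma^r_n$ classify Haefliger structures of codimension $n$ and class $C^r$. Let $B\overline\Gamma{}^r_n$ be the homotopy fiber of the normal bundle map $B\Gamma_n^r\to BO(n)$. The following theorem connects it with flat bundles.

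**Theorem 1** (Haefliger [Hae71]; Mather–Thurston [Thu74, Mat11]). *Let $r\ge1$. The space $B\overline\Gamma{}^r_n$ is $n$-connected. For an $n$-manifold $X$ without boundary, the homotopy fiber $B\overline{\mathrm{Diff}}{}^r_c(X)$ of $B\mathrm{Diff}^r_c(X)^\delta\to B\mathrm{Diff}^r_c(X)$ maps by a homology isomorphism to the space of compactly supported lifts of $TX$ to $B\Gamma^r_n$. For an open ball this space is $\Omega^nB\overline\Gamma{}^r_n$, and the map is adjoint to the classifying map of the universal foliated product.*

*Note on the Hölder category.* Class $C^{1+\alpha}$ means that first derivatives are locally $\alpha$-Hölder. Diffeomorphism groups carry the $C^1$ topology. We use Theorem 1 for non-integer $r$, as in [Tsu85, Tsu89b].

Tsuboi [Tsu89a] proved that $B\overline\Gamma{}^1_n$ is contractible. Bott's theorem shows that $B\overline\Gamma{}^2_n$ is not, for $n\geq 2$. Freedman [Fre20] points to this gap between $C^1$ and $C^2$ as the reason the two results can coexist. He asks for quantitative control of how far transition functions must stray for a flat connection to imitate curvature. Here we measure this by their Hölder exponent.

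Little has been known inside the gap; see the surveys [Tsu09, Nar24]. Tsuboi [Tsu89b] showed that the connectivity of $B\overline\Gamma{}^r_n$ tends to infinity as $r\to1$. The Godbillon–Vey class survives somewhat below $C^2$: to $r>3/2$ in codimension one [HK90], and to $r$ closer to $2$ in higher codimension. We know of no earlier obstruction for $r$ near $1$, and so of no earlier upper bound on the connectivity there.

A count of scales predicts the answer. At resolution $\epsilon$ a transversal has $\epsilon^{-n}$ cells. Across one cell the derivative of the holonomy varies by $\epsilon^\alpha$. If a characteristic number of degree $d$ collects about $\epsilon^{\alpha d}$ from each cell, it must vanish when $d>n/\alpha$. We prove that this count is correct in both directions, up to an additive constant.

For the obstruction we average the flat connections carried by nearby leaves. The curvature of the average contains a variance term, which is quadratically small. This is modeled on the commutator estimate used for Onsager's conjecture [CET94] and for $C^{1,\alpha}$ isometric embeddings [CDS12].

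For the construction we subdivide a cycle infinitely often and store the pieces in the wandering boxes of a Denjoy-type action of a lattice. This strategy is Tsuboi's [Tsu85, Tsu89a]. Its difficulty is that disjointly supported pieces do not simply add in homology: there are cross terms. The new ingredient is a combinatorial logarithm, related to the Eulerian idempotent of a Hopf algebra. It removes all cross terms using only rigid translations of the pieces, at a cost in regularity that does not grow with their number.

## 2. Theorems, Statements, and Questions

We begin with the obstruction.

**Theorem 2.** *Let $0<\alpha\le1$, and let $\nu$ be the normal bundle of a Haefliger structure of codimension $n$ and class $C^{1+\alpha}$. Every polynomial in the real Pontryagin classes of $\nu$ of degree*
$$d>\min\Big\{\frac{2n}{\alpha},\ \frac n\alpha+\frac{n(n+3)}2\Big\}$$
*vanishes.*

For $\alpha=1$ this is Bott's bound, with Lipschitz derivatives in place of $C^2$.

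**Extension.** The proof applies to any concave modulus of continuity $\omega$. Suppose that a $C^1$ structure on a closed oriented $d$-manifold has a nonzero Pontryagin number, with $d>n(n+3)/2$. If the derivatives of its transition functions have modulus $\omega$, then for some $c>0$ and *all* small $\epsilon$,
$$\omega(\epsilon)\ge c\,\epsilon^{\,n/(d-n(n+3)/2)}.$$
So a flat connection can imitate curvature in high degree only by being rough at every scale.

The next theorem shows that the main term $n/\alpha$ is correct.

**Theorem 3.** *Let $n\ge1$ and $0<\alpha<1$. Then $\pi_j(B\overline\Gamma{}^{1+\alpha}_n)\otimes\mathbb Q=0$ for $j<n\lceil1/\alpha\rceil-n$. In particular $H^d(BO(n);\mathbb Q)\to H^d(B\Gamma_n^{1+\alpha};\mathbb Q)$ is injective for $d\le n/\alpha-n$.*

Together they determine the rational connectivity up to a bounded error.

**Theorem 4.** *Let $n\ge2$ and $0<\alpha<1$. The space $B\overline\Gamma{}^{1+\alpha}_n$ has a nonzero rational homotopy group, and the least degree $c(n,\alpha)$ of such a group satisfies*
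$$\frac n\alpha-n\ \le\ c(n,\alpha)\ \le\ \frac n\alpha+\frac{n(n+3)}2+3 .$$
*Consequently, for real $r\ge1$, the space $B\overline\Gamma{}^r_n$ is contractible if and only if $r=1$.*

Here is the statement for bundles. A *multiple* of a bundle is a disjoint union of finitely many copies of it, at least one.

**Theorem 5.**

(a) *Let $X$ be a closed $n$-manifold and $B$ a smooth $X$-bundle over a closed oriented $p$-manifold. If $0<\alpha\le n/(p+2n)$, then a multiple of $B$ is cobordant to a $C^{1+\alpha}$-flat bundle.*

(b) *Let $n\geq 2$ be even and $p=4j>n(n+3)/2$. Let $L\to\mathbb{CP}^{2j}$ be the tautological line bundle, and let $B$ be the $S^n$-bundle $S(L\oplus\mathbb R^{n-1})$. If $1\geq\alpha>n/(p-n(n+3)/2)$, then no multiple of $B$ is cobordant to a $C^{1+\alpha}$-flat bundle.*

**Example.** For the $S^2$-bundles in (b) with $p\geq 8$, the critical regularity lies between $1+2/(p+4)$ and $1+2/(p-5)$.

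Bott's original non-integrable plane field, on $\mathbb{CP}^{2j+1}$, has normal bundle $\mathcal O(2)$. For $j\ge2$ it is not homotopic to a $C^r$ foliation when $r>1+2/(4j-5)$.

For surface bundles, the Miller–Morita–Mumford class $\kappa_i$ is rationally nonzero in large genus [Mil86, Mor87]. It stays nonzero on $C^{1+\alpha}$-flat bundles for $i\le1/\alpha-2$. It vanishes on all of them for $i>1/\alpha+5/2$.

These results have limits. Theorems 3 and 5(a) are rational, and Theorem 4 leaves an additive gap. We also obtain no control on the topology of the cobordism, so Freedman's semi-$s$-cobordism conjectures are not addressed.

**Question 1.** Does Theorem 3 hold integrally? What is the exact value of $c(n,\alpha)$?

**Question 2.** Theorem 2 is empty for $n=1$. Is $B\overline\Gamma{}^r_1$ contractible for some $r>1$?

## 3. Dynamics

Fix $\alpha\in(0,1)$ and an integer $m\geq1$ with $\alpha(m+1)<1$. Choose $\beta>m$ with
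$$\alpha(\beta+1)<1. \tag{1}$$
Put $\eta=1/(10n)$ and $\Lambda=(\mathbb Z^m)^n$. We call the elements of $\Lambda$ *sites* and write $|\cdot|$ for the $\ell^1$ norm. Let $\mathcal C_c$ be the cone of sites whose $mn$ coordinates are positive and have ratios at most $c$.

We use two elementary facts.

- Suppose $h_1,h_2,\dots$ are $C^{1+\alpha}$ diffeomorphisms supported in disjoint boxes of the torus $T^n$, with $\|Dh_i-I\|_\infty\to0$ and bounded Hölder seminorms $[Dh_i]_\alpha$. Then their product is a $C^{1+\alpha}$ diffeomorphism.
- Conjugating affinely into a box whose sides are all comparable to $\ell$ multiplies $[Dh]_\alpha$ by $O(\ell^{-\alpha})$.

**The circle.** This construction is a variant of those in [Pix77, Tsu95, DKN07]. Arrange intervals $I_u$, $u\in\mathbb Z^m$, lexicographically in $[0,1]$. Give them lengths proportional to $(1+|u|)^{-\beta}$, with total length one. Let $a_u:[0,1]\to I_u$ be affine and increasing.

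Choose a smooth vector field $Y$ on $[0,1]$ that vanishes on the middle third, and that vanishes with derivative $1$ at both ends. Let $w\in\mathbb Z^m$ act on $I_u$ by
$$a_{u+w}\circ\exp\Big(\log\frac{|I_u|}{|I_{u+w}|}\;Y\Big)\circ a_u^{-1}.$$
These maps define an action. The derivative is $1$ at the ends of $I_u$ and is $1+O(1/|u|)$ inside. Its Hölder seminorm on $I_u$ is $O(|u|^{\alpha\beta-1})$, which is bounded by (1). The intervals have full measure, so the action extends to a $C^{1+\alpha}$ action on $\mathbb R/\mathbb Z$. It is affine between middle thirds.

**The torus.** Take the product action of $\Lambda$ on $T^n$. For a site $\lambda$, let $Q_\lambda$ be the corresponding product of middle thirds. Let $a_\lambda:[-2,2]^n\to Q_\lambda$ be affine with positive diagonal linear part. Then $w\circ a_\lambda=a_{\lambda+w}$. For $\lambda$ within bounded distance of $\mathcal C_4$, all sides of $Q_\lambda$ are comparable to $(1+|\lambda|)^{-\beta}$.

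**Making room.** Let $\rho$ be a radial diffeomorphism from $\mathbb R^n$ onto the open unit ball. Take it to be the identity near $0$, with $|y|=\exp\exp\big(1/(1-|\rho(y)|)\big)$ for large $y$.

For $g(y)=e^ty+v$, extend $\hat g=\rho g\rho^{-1}$ by the identity outside the ball. The result is smooth jointly in $t$, $v$ and the point. Indeed, let $x$ be the distance to the unit sphere. A dilation changes $x$ by a function flat at $x=0$, and a translation changes $x$ and the angle by such functions.

Let $\chi$ be smooth away from $0$ and homogeneous of degree zero, equal to $1$ on $\mathcal C_3$ and to $0$ outside $\mathcal C_4$. For a large parameter $L$, set
$$t_\lambda=\chi(\lambda)\log^+(|\lambda|/L),\qquad \varphi_\lambda(y)=a_\lambda\,\rho(e^{-t_\lambda}y).$$
For fixed $w$, the difference $t_\lambda-t_{\lambda+w}$ is $O(\log|\lambda|/|\lambda|)$ as $\lambda\to\infty$, and it is $O(1/L)$ uniformly in $\lambda$.

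Modify the action of $w$ on each $Q_\lambda$ to $a_{\lambda+w}\hat g\,a_\lambda^{-1}$, where $g$ is dilation by $e^{t_\lambda-t_{\lambda+w}}$. This is again an action. It is of class $C^{1+\alpha}$ by (1) and the two facts above, since only boxes near $\mathcal C_4$ are affected. From now on we use the modified action. It satisfies
$$w\circ\varphi_\lambda=\varphi_{\lambda+w}.$$

For a family $f=(f_\lambda)$ of diffeomorphisms of $\mathbb R^n$, let $\Pi(f)$ equal $\varphi_\lambda f_\lambda\varphi_\lambda^{-1}$ on the image of each $\varphi_\lambda$, and the identity elsewhere. The assignment $\Pi$ is multiplicative and $\Lambda$-equivariant.

**Definition.** A tuple $(h_0,\dots,h_p)$ of diffeomorphisms of $T^n$ is *admissible* if at every point every convex combination of the $Dh_i$ is invertible. This property is preserved by simultaneous right composition.

**Proposition 1.** *Fix $R>0$ and a finite set $W\subset\Lambda$. Take $L$ large, and then $L'$ large. Consider families $f_\lambda=\tau_\lambda\circ f'_\lambda$ that are trivial unless $\lambda\in\mathcal C_3$ and $|\lambda|\ge L'$, and such that:*

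- *$\tau_\lambda$ is a translation of length at most $R$;*
- *$f'_\lambda$ is supported in the ball of radius $R$, with $\|Df'_\lambda-I\|\le\eta$ and $\|f'_\lambda-\mathrm{id}\|_{C^{1+\alpha}}=O(1/|\lambda|)$.*

*Then each $\Pi(f)$ is a $C^{1+\alpha}$ diffeomorphism. Moreover, any tuple of maps of the form $w\circ\Pi(f)$, with $w\in W$, is admissible.*

*Proof.* On the sites in question, $e^{-t_\lambda}=L/|\lambda|$. The translation $\tau_\lambda$ contributes $a_\lambda\hat g a_\lambda^{-1}$, where $g$ is a translation of length $O(1/|\lambda|)$. Its Hölder seminorm is $O(|\lambda|^{\alpha\beta-1})$.

For large $L'$, the map $\varphi_\lambda$ is affine on the ball of radius $R$, with all scale factors comparable to $|\lambda|^{-\beta-1}$. So $f'_\lambda$ contributes a seminorm $O(|\lambda|^{\alpha(\beta+1)-1})$. Both bounds are uniform by (1), which proves the first claim.

Outside the boxes, the derivative of $w\circ\Pi(f)$ is positive diagonal. On $Q_\lambda$ the map is $a_{\lambda+w}\circ\hat g\circ\tilde f\circ a_\lambda^{-1}$, where $\tilde f$ is a rescaling of $f'_\lambda$ and $g$ is as close to the identity as we like. Its derivative is therefore $\Delta(I+Z)(Da_\lambda)^{-1}$, with $\Delta$ positive diagonal and $\|Z\|\le2\eta$.

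The matrix $\Delta(I+Z)$ has positive diagonal and is strictly diagonally dominant by rows. Such matrices form a convex set of invertible matrices. ∎

## 4. The Local Models

There are two models: an averaged connection for Theorem 2, and a logarithm for Theorem 3.

### The averaged connection

**Lemma 1.** *Let $M$ be a closed manifold with a Haefliger structure of codimension $n$ and class $C^{1+\alpha}$. For small $\epsilon>0$ the normal bundle $\nu$ has a smooth connection with the following property. At each point there are bounded covectors $\xi_i$ $(1\le i\le n)$ and $\sigma_{ij}$ $(1\le i\le j\le n)$ such that, in an orthonormal frame, every entry of the curvature has the form*
$$\epsilon^{\alpha-1}\sum_i\xi_i\wedge O(1)+\epsilon^{\alpha}\sum_{i\le j}\sigma_{ij}\wedge O(1)+O(\epsilon^{2\alpha}). \tag{2}$$
*All bounds are independent of $\epsilon$ and of the point.*

*Proof.* The structure is given by a finite cover $U_i$, continuous maps $f_i:U_i\to\mathbb R^n$, and a cocycle of germs $g_{ji}$ at the points $f_i(y)$, with $f_j=g_{ji}f_i$. Shrink the cover. Then the germs have representatives on balls of a fixed radius. These are locally independent of $y$, satisfy the cocycle identity, and have uniform $C^{1+\alpha}$ bounds.

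Give $\nu$ a smooth structure and a metric. It comes with continuous frames $\hat P_i(y):\mathbb R^n\to\nu_y$ satisfying $\hat P_j\,Dg_{ji}=\hat P_i$. Choose smooth approximations $P_i$ of $\hat P_i$ and $c_i$ of $f_i$, and a smooth partition of unity $\zeta_i$. For $y\in U_i$ and $x$ near $f_i(y)$, put
$$F(y,x)=\sum_j\zeta_j(y)\,P_j(y)\big(g_{ji}(x)-c_j(y)\big)\in\nu_y .$$
With the exact data in place of the approximations, $F$ would vanish at $x=f_i(y)$, with derivative $\hat P_i(y)$ there. So for close approximations, $F(y,\cdot)$ maps a neighborhood of $f_i(y)$ diffeomorphically onto a ball of uniform radius about $0$. Changing $i$ only reparametrizes $x$ by a map locally independent of $y$. Also, $F$ is smooth in $y$ with values in the $C^{1+\alpha}$ functions of $x$.

Work in a local orthonormal frame, and let $d$ denote differentiation in $y$ alone. For fixed $x$, the map $D_xF(\cdot,x)$ is a smooth frame of $\nu$. It is parallel for the flat connection
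$$\theta^x=-d(D_xF)\,(D_xF)^{-1},\qquad d\theta^x+\theta^x\wedge\theta^x=0 .$$
This connection is unchanged by reparametrizing $x$, and it is $\alpha$-Hölder in $x$.

Choose a smooth function $\phi\ge0$ such that $\phi(|v|^2)$ is supported in the unit ball and has integral one. Put
$$w=\epsilon^{-n}\phi(|F|^2/\epsilon^2)\,|\det D_xF|,\qquad \theta=\int w\,\theta^x\,dx .$$
The measure $w\,dx$ is independent of the chart and has mass one. So $\theta$ is a smooth global connection. Using flatness of $\theta^x$ and $\int dw\,dx=0$, its curvature is
$$d\theta+\theta\wedge\theta=\int dw\wedge(\theta^x-\theta)\,dx-\int w\,(\theta^x-\theta)\wedge(\theta^x-\theta)\,dx. \tag{3}$$

Fix $y$, and let $x_0$ be the zero of $F(y,\cdot)$. On the support of $w$ we have $|x-x_0|=O(\epsilon)$, so $\theta^x-\theta=O(\epsilon^\alpha)$. Thus the second term of (3) is $O(\epsilon^{2\alpha})$.

For the first term, let $\xi=dF(y,x_0)$, let $\sigma$ be the symmetric part of $\theta^{x_0}$, and write $v=F(y,x)$. Taylor's formula in $x$ gives $dF=\xi-\theta^{x_0}v+O(\epsilon^{1+\alpha})$. Hence
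$$d|F|^2=2\langle v,\xi\rangle-2\langle v,\sigma v\rangle+O(\epsilon^{2+\alpha}),\qquad d\log|\det D_xF|=-\operatorname{tr}\sigma+O(\epsilon^\alpha).$$
It follows that
$$dw=\epsilon^{-n}\Big(\epsilon^{-1}\sum_i O(1)\,\xi_i+\sum_{i\le j}O(1)\,\sigma_{ij}+O(\epsilon^\alpha)\Big),$$
where each $O(1)$ is a scalar function of $x$. This form is supported on a set of volume $O(\epsilon^n)$. Substituting in (3) gives (2). ∎

### The logarithm

Fix $k\ge1$ and let $A=\mathbb Z^{2^k}$. For finite nonempty sets $S,E\subset A$, let $N_S(E)$ be the number of translates of $S$ contained in $E$.

**Lemma 2.** *There are rational numbers $c_E$, finitely many of them nonzero, such that $\sum_Ec_E|E|=1$ and*
$$\sum_Ec_E\,N_{S_1}(E)\cdots N_{S_j}(E)=0\qquad\text{whenever } j\ge2\text{ and }\sum_i|S_i|\le k .$$

*Proof.* For $1\le e\le k$, let $\mathcal B_e$ be the set of unordered partitions of $\{1,\dots,e\}$ into two nonempty blocks. Choose uniformly at random distinct basis vectors $u_\pi\in A$, one for each $\pi\in\mathcal B_e$. Independently, choose at random one block $I_\pi$ of each $\pi$.

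For $\mathcal J\subset\mathcal B_e$, define $x^{\mathcal J}\in A^e$ by
$$x_i^{\mathcal J}=\sum_{\pi\in\mathcal J,\ i\in I_\pi}u_\pi .$$
With $A$ acting diagonally on $A^e$, put
$$\mu_e=\mathbb E\sum_{\mathcal J\subset\mathcal B_e}(-1)^{|\mathcal J|}[x^{\mathcal J}]\ \in\ \mathbb Q[A^e/A].$$
These elements have three properties.

1. $\mu_e$ is invariant under permutations of $\{1,\dots,e\}$.
2. The part of $\mu_e$ supported on $x_{e-1}=x_e$ is $\mu_{e-1}$. Indeed, the two coordinates agree exactly when no member of $\mathcal J$ separates $e-1$ from $e$. The partitions that do not separate them form a copy of $\mathcal B_{e-1}$.
3. For each $\pi=\{I,I'\}$, the image of $\mu_e$ in $\mathbb Q[A^I/A\times A^{I'}/A]$ is zero. Indeed, adding $\pi$ to $\mathcal J$ reverses the sign and only translates one block relative to the other.

By properties 1 and 2, the coefficient of $[x]$ in $\mu_e$ depends only on the set $S=\{x_1,\dots,x_e\}$ up to translation. Call it $\mu(S)$. It is nonzero for only finitely many translation classes, and it equals $1$ on a point.

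Consider the matrix $N_S(E)$, indexed by translation classes of sets with at most $k$ points. It is unitriangular with respect to cardinality, and each $E$ contains only finitely many $S$. Solving from the largest cardinality downward, we find finitely many $c_E$ with
$$\sum_Ec_EN_S(E)=\mu(S)\qquad\text{for all }|S|\le k .$$
Equivalently, $\sum_Ec_E\sum_{x\in E^e}[x]=\mu_e$ for $e\le k$. The case $e=1$ gives $\sum c_E|E|=1$.

Now let $e=\sum|S_i|$. The product $\prod_iN_{S_i}(E)$ is one coefficient of the image of $\sum_{x\in E^e}[x]$ in $\mathbb Q\big[\prod_iA^{|S_i|}/A\big]$. For $j\ge2$ this projection factors through one of those in property 3. ∎

For a pointed simplicial set $Y$, write $\tilde C(Y)$ for its normalized rational chains modulo the base point. Let $Y^A$ be the weak product, consisting of families indexed by $A$ with finitely many nontrivial entries. For a finite set $E\subset A$, let $\psi_E:Y\to Y^A$ put a copy of a simplex at each point of $E$.

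For a finite list $Y=(Y_1,\dots,Y_q)$, define the complex of *cross terms*
$$\mathrm{Cr}(Y)=\ker\Big(\tilde C\big(\textstyle\prod_tY_t\big)\to\bigoplus_t\tilde C(Y_t)\Big).$$
Apply $\psi_E$ to all factors at once, and put $\Theta=\sum_Ec_E\psi_E$. Group homology with coefficients in a complex means hyperhomology.

**Lemma 3** (Logarithm Lemma). *Suppose the $Y_t$ are connected and a group $H$ acts on each of them, fixing the base point. Then for $i\le k$ the map*
$$\Theta:H_i\big(H^q;\mathrm{Cr}(Y)\big)\to H_i\big((H\times A)^q;\mathrm{Cr}(Y^A)\big)$$
*is zero.*

*Proof.* By the Künneth theorem, the projections onto smash products give an equivariant quasi-isomorphism
$$\mathrm{Cr}(Y^A)\to\bigoplus_{(S_t)}\tilde C\Big(\bigwedge_{t:\,S_t\ne\emptyset}Y_t^{\wedge S_t}\Big).$$
The sum runs over lists of finite subsets $S_t\subset A$, at least two of which are nonempty. The component of $\psi_E$ at $(S_t)$ is the reduced diagonal if every $S_t$ lies in $E$, and is zero otherwise.

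The group $A^q$ permutes the summands by translating each $S_t$ separately, and this identifies the corresponding reduced diagonals. By Shapiro's lemma the target homology is a direct sum over the orbits. On the orbit of $(S_t)$, the map $\psi_E$ equals $\prod_{S_t\ne\emptyset}N_{S_t}(E)$ times a map independent of $E$.

If $\sum|S_t|\le k$, this component of $\Theta$ vanishes by Lemma 2. If $\sum|S_t|>k$, the smash product has no reduced homology in degrees at most $k$, so the target of the component is zero. ∎

## 5. Proofs

*Proof of Theorem 2 and its Extension.* Rational homology is spanned by images of closed oriented manifolds. So it suffices to evaluate a Pontryagin monomial of degree $d=2j$ on such a manifold $M$ of dimension $d$.

Use the connection of Lemma 1. The Chern–Weil form is a sum of products of $j$ curvature entries. Expand each product according to (2), and let $u$ and $v$ count the factors of the first and second kind. By antisymmetry, a nonzero term has $u\le n$ and $v\le n(n+1)/2$. Its size is
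$$O\big(\epsilon^{-u}\,(\epsilon^{\alpha})^{\,d-u-v}\big).$$
We have $d-u-v\ge d-n(n+3)/2$. Since $u+v\le j$, we also have $d-u-v\ge d/2$. The characteristic number is therefore bounded by
$$C\,\epsilon^{-n}(\epsilon^\alpha)^{\max\{d/2,\ d-n(n+3)/2\}}. \tag{4}$$
It does not depend on $\epsilon$, and under the hypothesis (4) tends to zero.

For the Extension, replace $\epsilon^\alpha$ by $\omega(\epsilon)$ throughout Lemma 1 and in (4). Concavity gives $\omega(C\epsilon)\le C\omega(\epsilon)$ for $C\geq 1$, so the estimates are unchanged. ∎

*Proof of Theorem 3.* Write $B\overline\Gamma=B\overline\Gamma{}^{1+\alpha}_n$ and use rational coefficients. By Theorem 1 and the rational Hurewicz theorem, it suffices to show that the Hurewicz map vanishes in each degree $n+k<n\lceil1/\alpha\rceil-n$ with $k\geq1$. For such $k$, the integer $m=\lceil(k+1)/n\rceil$ satisfies $\alpha(m+1)<1$. We use Section 3 with this $m$, and Lemmas 2 and 3 with this $k$.

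**Step 1: foliated products.** Admissible tuples of $C^{1+\alpha}$ diffeomorphisms of $T^n$, modulo right composition, form a simplicial set $\mathcal T$. It carries a flat $T^n$-bundle. The vertical tangent bundle is framed by $\sum s_iDh_i$, where the $s_i$ are barycentric coordinates. Taking total spaces gives a homomorphism
$$\Phi:H_k(\mathcal T)\to H_{n+k}(B\overline\Gamma).$$

Let $G$ be the group of $C^{1+\alpha}$ diffeomorphisms of $\mathbb R^n$ compactly supported in the open unit ball. Let $\mathcal X$ be the simplicial set of tuples $(f_0,\dots,f_p)$ in $G$, modulo right composition, with $\|D(f_if_j^{-1})-I\|\le\eta$ for all $i,j$. It has one vertex. The *size* of a simplex is $\max\|f_if_j^{-1}-\mathrm{id}\|_{C^{1+\alpha}}$.

A $k$-cycle $z$ of $\mathcal X$ can be placed in $T^n$ by an affine embedding of the ball with positive diagonal linear part. The class $\Phi(z)$ does not depend on the embedding. Placing $z$ simultaneously in $N$ disjoint such balls gives $N\Phi(z)$. This is because the framed structure is constant outside the balls, so their contributions to $H_{n+k}(B\overline\Gamma)$ add.

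An element of $\pi_{n+k}(B\overline\Gamma)$ gives a class in $H_k(\Omega^nB\overline\Gamma)$. By Theorem 1 that class comes from a cycle of foliated products. Subdivide the cycle finely and straighten its simplices by affine interpolation. We obtain a cycle $z$ of $\mathcal X$ that satisfies the bound with $\eta/10$ in place of $\eta$, and $\Phi(z)$ is the Hurewicz image. We must show that $\Phi(z)=0$.

**Step 2: families over the sites.** Call a set of sites *near the cone* if it lies within bounded distance of $\mathcal C_2$. Let $\mathcal A_0$ be the simplicial set of families $(x_\lambda)_{\lambda\in\Lambda}$ of simplices of $\mathcal X$ that are trivial outside a set near the cone and have size $O(1/(1+|\lambda|))$.

Let $\mathcal A_s=\mathcal A_0^{\mathbb Z^s}$ be the weak product. We call the elements of $\mathbb Z^s$ *lanes*. Let $J_s$ be the group of bounded functions $\Lambda\to\mathbb Z^s$ supported near the cone. It acts on $\mathcal A_s$ by shifting the lanes at each site separately. The group $\Lambda$ acts by shifting sites, so $J_s\rtimes\Lambda$ acts.

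For a set $T$ of sites, let $\mathcal A_s(T)$ consist of the families supported on $T$. Define
$$\mathcal K_s=\ker\Big(\tilde C(\mathcal A_s)\to\prod_\lambda\tilde C(\mathcal A_s(\{\lambda\}))\Big),\qquad \mathcal L=\tilde C(\mathcal A_0)/\mathcal K_0 .$$
An element of $\mathcal L$ is determined by the chain it induces at each site.

**Step 3: the infinite subdivision.** Put $z$ at the single site $(2,1,\dots,1)$. We claim that it is zero in $H_k(\Lambda;\mathcal L)$.

Let a finite $k$-dimensional $\Delta$-complex carry $z$. Replace each $p$-simplex by the region $\{a\in\mathbb R_{\ge0}^{p+1}:|a|\ge1\}$. Triangulate this region by the hyperplanes $a_i+\dots+a_j\in\mathbb Z$, and order its vertices in decreasing lexicographic order. These choices are compatible with faces, and the level $|a|=1$ is the original simplex. We obtain a locally finite $(k+1)$-chain with boundary $\pm z$.

Over a simplex $(f_0,\dots,f_p)$, attach to the vertex $a$ the diffeomorphism
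$$f_a=\frac1{|a|}\sum_i a_if_i .$$
This commutes with right composition and with passing to faces. For adjacent vertices,
$$f_af_{a'}^{-1}-\mathrm{id}=(f_a-f_{a'})\circ f_{a'}^{-1}.$$
So each small simplex lies in $\mathcal X$ and has size $O(1/|a|)$.

Also attach a site to $a$. Let $b$ be the decreasing rearrangement of $a$, padded with zeros to length $mn\ge k+1$. Put $\lambda(a)=b+|b|(1,\dots,1)\in\mathcal C_2$. This is compatible with faces and boundedly many-to-one. It sends adjacent vertices to sites a bounded distance apart, and it sends the whole level $|a|=1$ to $(2,1,\dots,1)$.

The Alexander–Whitney map turns our chain into an infinite sum of terms $(\lambda_0,\dots,\lambda_i)\otimes x$, with $x$ a simplex of $\mathcal X$. Replace each term by
$$(0,\lambda_0-\lambda_1,\dots,\lambda_0-\lambda_i)\otimes(x\text{ placed at the site }\lambda_0).$$
In the homogeneous bar complex of $\Lambda$, this replacement commutes with the boundary. Only finitely many first factors occur. Each site receives boundedly many terms, all of the required size. So the terms assemble into finitely many families. They form a *finite* chain with coefficients in $\mathcal L$ and boundary $\pm z$, which proves the claim.

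By the long exact sequence, the class of $z$ in $H_k(\Lambda;\tilde C\mathcal A_0)$ comes from a class $z'\in H_k(\Lambda;\mathcal K_0)$.

**Step 4: removing the cross terms.** Put $s'=s+2^k$, so that $\mathcal A_{s'}=\mathcal A_s^A$. The maps $\psi_E$ act site by site. So $\Theta$ is a chain map $\tilde C\mathcal A_s\to\tilde C\mathcal A_{s'}$ that sends $\mathcal K_s$ to $\mathcal K_{s'}$. It is equivariant for the inclusion $J_s\rtimes\Lambda\subset J_{s'}\rtimes\Lambda$. We claim that
$$\Theta:H_i(J_s;\mathcal K_s)\to H_i(J_{s'};\mathcal K_{s'})\quad\text{is zero for } i\le k. \tag{5}$$

A cycle involves finitely many functions in $J_s$ and finitely many families. All are supported on one set near the cone. Partition that set into $T_1,\dots,T_q$ so that the following are constant on each part:

- each of the functions;
- which of the families agree at a site;
- which of the families are degenerate at a site, and in which directions.

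A combination of these families that vanishes at every site then vanishes in each $\tilde C(\mathcal A_s(T_t))$. So the cycle comes from $H_i\big((\mathbb Z^s)^q;\mathrm{Cr}(Y)\big)$, where $Y_t=\mathcal A_s(T_t)$. Lemma 3 gives (5).

Now consider the spectral sequences
$$H_p\big(\Lambda;H_i(J_s;\mathcal K_s)\big)\Rightarrow H_{p+i}(J_s\rtimes\Lambda;\mathcal K_s).$$
By (5), the map $\Theta$ strictly lowers the filtration in total degree $k$. Hence $\Theta^{k+1}z'=0$.

Take $s=(k+1)2^k$. It follows that $\Theta^{k+1}z$ is zero in $H_k(J_s\rtimes\Lambda;\tilde C\mathcal A_s)$. This group is the homology of the Borel construction
$$\mathcal Y=E(J_s\rtimes\Lambda)\times_{J_s\rtimes\Lambda}\mathcal A_s$$
relative to its base-point section. The cycle $\Theta^{k+1}z$ lies in a fiber and $k\geq1$. Therefore it bounds in a finite subcomplex $\mathcal Y'\subset\mathcal Y$.

Multiplying out the $k+1$ factors, we have
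$$\Theta^{k+1}z=\sum_Ec'_E\,\psi_Ez,\qquad \sum_Ec'_E|E|=1, \tag{6}$$
where $E$ now ranges over finite subsets of $\mathbb Z^s$.

**Step 5: realization on the torus.** Represent the simplices of $\mathcal Y'$ as $(g_0,\dots,g_p;x)$ with $g_0=1$ and $x\in\mathcal A_s$. Only finitely many lanes, elements of $J_s$ and elements of $\Lambda$ occur.

Choose a homomorphism from $\mathbb Z^s$ to the translations of $\mathbb R^n$ by $3\mathbb Z\times0$ that is injective on these lanes. Place the contents of each lane in the corresponding translate of the unit ball. These translates are disjoint. So $x$ becomes a tuple $(F_0,\dots,F_p)$ of families of diffeomorphisms of $\mathbb R^n$, with $F_0$ trivial. An element of $J_s$ becomes a family of translations.

All supports and translations are bounded by some $R$. Let $W$ consist of the $\Lambda$-components of the $g_i^{-1}$, and choose $L$ and $L'$ as in Proposition 1. Add a large multiple of $(1,\dots,1)$ to all site labels. This is an automorphism of $\mathcal Y$, and afterwards every site in use lies in $\mathcal C_3$ and has norm at least $L'$.

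Let $J_s\rtimes\Lambda$ act on $T^n$ through $\Pi$ and the action of Section 3. Send
$$(g_0,\dots,g_p;x)\longmapsto\big(g_0^{-1}\Pi(F_0),\ \dots,\ g_p^{-1}\Pi(F_p)\big).$$
Since $\Pi$ is equivariant, this is well defined modulo right composition and commutes with faces and degeneracies. By Proposition 1 the tuples are of class $C^{1+\alpha}$ and admissible. We have thus built a simplicial map $\mathcal Y'\to\mathcal T$.

This map sends $\psi_Ez$ to $z$ placed simultaneously in $|E|$ disjoint balls. The cycle (6) bounds in $\mathcal Y'$, so Step 1 gives
$$0=\sum_Ec'_E\,|E|\,\Phi(z)=\Phi(z).$$
This proves the first assertion of the theorem. The second follows from the Serre spectral sequence of $B\Gamma_n^{1+\alpha}\to BO(n)$. ∎

*Proof of Theorem 4.* The lower bound is Theorem 3.

For the upper bound, let $d$ be the least multiple of $4$ exceeding $n/\alpha+n(n+3)/2$. Since $n\geq2$, the class $p_1^{d/4}$ is nonzero in $H^d(BO(n);\mathbb Q)$. By Theorem 2 it vanishes on $B\Gamma_n^{1+\alpha}$. The Serre spectral sequence then shows that the fiber has nonzero reduced rational homology in some degree at most $d-1$. The fiber is simply connected, so $c(n,\alpha)\le d-1$.

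The same argument shows that $B\overline\Gamma{}^r_n$ is not contractible for any $r>1$, since a $C^r$ structure is $C^{1+\alpha}$ for small $\alpha$. The case $r=1$ is Tsuboi's theorem [Tsu89a]. ∎

*Proof of Theorem 5 and the Example.* (a) The space of lifts in Theorem 1 is the space of sections of a fibration over $X$ with fiber $B\overline\Gamma{}^{1+\alpha}_n$. This fiber is $n$-connected. By Theorem 3 its homotopy groups are torsion in degrees below $n/\alpha-n$, and $n/\alpha-n\ge p+n$.

By obstruction theory over the finite $n$-complex $X$, the section space is connected, its fundamental group is abelian, and its homotopy groups are torsion in degrees below $p$. Hence $B\overline{\mathrm{Diff}}{}^{1+\alpha}(X)$ has no reduced rational homology in degrees below $p$. It follows that
$$H_i\big(B\mathrm{Diff}^{1+\alpha}(X)^\delta;\mathbb Q\big)\to H_i\big(B\mathrm{Diff}^{1+\alpha}(X);\mathbb Q\big) \tag{7}$$
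is onto for $i\le p$. The same is then true of rational oriented bordism in degree $p$, which is the assertion.

(b) Let $T$ be the vertical tangent bundle of $B$. Then $T\oplus\mathbb R$ is the pullback of $L\oplus\mathbb R^{n-1}$. Since $n$ is even, $e(T)$ integrates to $2$ on each fiber. So
$$\int_Be(T)\,p_1(T)^j=\pm2 .$$
This number is an additive cobordism invariant of bundles. On a $C^{1+\alpha}$-flat bundle, $T$ is the normal bundle of a $C^{1+\alpha}$ foliation. There $p_1(T)^j=0$ by Theorem 2, because $4j>n/\alpha+n(n+3)/2$.

For the Example, the first statement is the case $n=2$ of (a) and (b). The second follows from Theorem 2, because $p_1(\mathcal O(2))^j\ne0$ on $\mathbb{CP}^{2j+1}$.

For the third, recall that $\kappa_i$ is the fiber integral of $e(T)^{i+1}$, and that $e(T)^2=p_1(T)$. Thus $e(T)^{i+1}$ is divisible by a Pontryagin monomial of degree at least $2i$. That monomial vanishes on flat bundles when $2i>2/\alpha+5$. The argument for (7) applies equally to orientation-preserving diffeomorphisms. It shows that $\kappa_i$ survives when $2i\le2/\alpha-4$. ∎

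## References

[Bot70] R. Bott, *On a topological obstruction to integrability*, Proc. Sympos. Pure Math. 16 (1970), 127–131.

[CDS12] S. Conti, C. De Lellis and L. Székelyhidi Jr., *h-principle and rigidity for $C^{1,\alpha}$ isometric embeddings*, Abel Symp. 7 (2012), 83–116.

[CET94] P. Constantin, W. E and E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994), 207–209.

[DKN07] B. Deroin, V. Kleptsyn and A. Navas, *Sur la dynamique unidimensionnelle en régularité intermédiaire*, Acta Math. 199 (2007), 199–262.

[Fre20] M. Freedman, *Controlled Mather-Thurston theorems*, arXiv:2006.00374.

[Hae71] A. Haefliger, *Homotopy and integrability*, Lecture Notes in Math. 197 (1971), 133–163.

[HK90] S. Hurder and A. Katok, *Differentiability, rigidity and Godbillon-Vey classes for Anosov flows*, Publ. Math. IHÉS 72 (1990), 5–61.

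[Mat11] J. Mather, *On the homology of Haefliger's classifying space*, in Differential Topology, C.I.M.E. Summer Schools 73, Springer, 2011, 71–116.

[Mil86] E. Miller, *The homology of the mapping class group*, J. Differential Geom. 24 (1986), 1–14.

[Mor87] S. Morita, *Characteristic classes of surface bundles*, Invent. Math. 90 (1987), 551–577.

[Nar24] S. Nariman, *Foliations and diffeomorphism groups*, arXiv:2401.04047.

[Pix77] D. Pixton, *Nonsmoothable, unstable group actions*, Trans. Amer. Math. Soc. 229 (1977), 259–268.

[Thu74] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974), 304–307.

[Tsu85] T. Tsuboi, *On the homology of classifying spaces for foliated products*, Adv. Stud. Pure Math. 5 (1985), 37–120.

[Tsu89a] T. Tsuboi, *On the foliated products of class $C^1$*, Ann. of Math. 130 (1989), 227–271.

[Tsu89b] T. Tsuboi, *On the connectivity of the classifying spaces for foliations*, Contemp. Math. 96 (1989), 319–331.

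[Tsu95] T. Tsuboi, *Homological and dynamical study on certain groups of Lipschitz homeomorphisms of the circle*, J. Math. Soc. Japan 47 (1995), 1–30.

[Tsu09] T. Tsuboi, *Classifying spaces for groupoid structures*, Contemp. Math. 498 (2009), 67–81.
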